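\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\begin{document}
\title[KdV equation in a quarter plane]{Chaotic solutions of the KdV equation with periodic boundary data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the KdV equation on the half-line, with zero initial data and smooth time-periodic Dirichlet data, has chaotic solutions. For a one-parameter family of such data, the values of the solution at a fixed point, read once per period, realize every binary sequence. This property persists under small perturbations of the data. The proof uses trace formulas for the Weyl function to control an infinite train of solitons.
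\end{abstract}
\maketitle

\section{Introduction}

We study the Korteweg--de Vries (KdV) equation in a quarter plane,
\begin{equation}\label{KdV}
\begin{cases}
q_t+cq_x-6qq_x+q_{xxx}=0,\quad x>0,\ t>0,\\
q(x,0)=0,\quad q(0,t)=h(t),
\end{cases}
\end{equation}
where $c$ is a real constant and $h$ is a smooth real function. With $c=1$ and elevation $-q$, this is the standard model of a channel of still water driven by a wavemaker \cite{BPS}.

On the whole line KdV is solved by the inverse scattering transform, and much work has gone into finding how far that method reaches. Rybkin \cite{Ryb} used Hardy spaces to obtain trace formulas that represent the solution for all short-range data. Recent preprints treat square integrable data \cite{L2} and construct the flow for all smooth bounded data \cite{Wang}. On the line the Schr\"odinger operator moves isospectrally. In \eqref{KdV} it does not, and the evolution of its spectral data involves $q_x(0,t)$ and $q_{xx}(0,t)$, which are not prescribed. Fokas' method \cite{Fokas} ties these functions to $h$, but gives little control at large times if $h$ does not decay. Deift \cite[Problem 14]{Deift} singled out this difficulty, taking the periodically driven nonlinear Schr\"odinger equation as his example. He raised the possibility that a boundary value problem for an integrable equation is not integrable at all.

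We prove that \eqref{KdV} can be chaotic. For every $c$ we construct smooth functions $h_0,h_1$ with a common period $P$, a point $(x_0,t_0)$, and disjoint compact intervals $I_0,I_1$ with the following property. For every sequence $\xi_n\in\{0,1\}$ there is a number $\sigma$ such that the solution with $h=h_0+\sigma h_1$ satisfies
\begin{equation}\label{main}
q(x_0,t_0+nP)\in I_{\xi_n},\qquad n=1,2,\dots
\end{equation}
(Theorem \ref{thm} has the full statement). Thus a medium that starts at rest and is driven periodically can respond like a sequence of coin tosses. In particular the response need not be asymptotically almost periodic, and its sensitivity to the data can grow exponentially in time.

The mechanism is as follows. The boundary emits a regular train of fast solitons. Each of them shifts all slower waves back toward the boundary. Radiation is therefore absorbed, while solitons of one particular small amplitude stay in place on average. The speed of such a slow soliton can be changed by weak boundary pulses, by an amount that depends on its position. In each period we emit one new slow soliton and let it interact with the one left from the previous period. The resulting return map stretches and folds.

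The main difficulty is to justify this for infinite time, since the number of solitons grows without bound. We work with the Weyl function instead of $q$. A distant soliton is then a pole with a very small residue, and the entire train is a small perturbation. Trace formulas in the spirit of \cite{Ryb} recover the unknown boundary values and close the estimates.

Earlier work points to periodic behavior. Eventual periodicity is seen in experiments \cite{BPS}, and the problem of proving it is discussed in \cite{BF}. It has been proved for the linearized equation \cite{BW,SWY,MMH}, for the damped equation with small data \cite{BSZ}, and to second order in the amplitude \cite{BL}. The computations in \cite{SWY} support it for the full equation. The generation of soliton trains by boundary data was studied formally and numerically in \cite{MS}. Chaotic scattering off a boundary was found numerically for the sine-Gordon equation \cite{ADP}; see \cite{AK} for a survey. For the Cauchy problem, almost periodicity in time can fail for almost periodic initial data \cite{CKV,LP}, which is a different phenomenon. We know of no earlier proof of chaos for \eqref{KdV} in the literature.

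Section \ref{notation} fixes notation and Section \ref{algebra} introduces our function space. Section \ref{weyl} derives the evolution of the Weyl function and the trace formulas. In Section \ref{stab} we prove stability of the soliton train, and in Section \ref{ops} we show how to operate on slow solitons. Section \ref{chaos} contains the main theorem. A finite-dimensional computation is left to the Appendix.

\section{Notations}\label{notation}

\begin{itemize}
\item $T$ is a large integer, and
\[
a=T^{-2/3},\qquad \eps=\exp(-T^{1/4}),\qquad \zeta=\eps^{10}.
\]
\item The scaling
\begin{equation}\label{scaling}
q(x,t)=\lambda^2\tilde q(\lambda x,\lambda^3t)
\end{equation}
replaces $c$ by $c/\lambda^2$. So we may and do assume $|c|\le a^2$. All estimates are uniform in such $c$.
\item $C$ denotes constants independent of $T$, and $\Lambda$ denotes quantities of the form $CT^C$. Both may change from line to line. The symbol $o(1)$ refers to $T\to\infty$. Note that $\Lambda\eps^r=o(1)$ for every $r>0$.
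\item We put
\[
\omega(\kappa)=4\kappa^3+c\kappa,\qquad
\Theta(\kappa)=2T\omega(\kappa)-2\log\frac{1+\kappa}{1-\kappa}.
\]
Since $cT\to0$, the function $\Theta$ has a zero $k\sim(2T)^{-1/2}$, and $\Theta'(k)\to8$. Fast solitons will have $\kappa\approx1$ and slow ones $\kappa\approx k$.
\item Let $D$ be a disc with center $K$ and radius $r$, and let $u=\sum_{j\in\mathbb Z}u_j(\kappa-K)^j$ on $\partial D$. Then $\|u\|_D=\sum|u_j|r^j$, and $P_Du$ is the sum over $j<0$. This norm is submultiplicative and $P_D$ is a contraction. For meromorphic $u$, $P_Du$ is the sum of the principal parts in $D$. If $v$ is analytic in $\overline D$, then $P_D(vu)=P_D(vP_Du)$.
\item For $K\in\{1,k\}$ we write $D_K=\{|\kappa-K|<K/10\}$ and $P_K=P_{D_K}$. Also $\Omega=\{\operatorname{Re}\kappa\ge-a\}\setminus(D_1\cup D_k)$.
\end{itemize}

\section{An algebra of Hardy type}\label{algebra}

Let $\phi(\alpha)=e^{2a\alpha}(1+a\alpha)^2$, so that $\phi(0)=1$, $\phi'\ge2a\phi$ and $|\phi^{(j)}|\le Ca^j\phi$ for $\alpha\ge0$. Put
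\[
\|f\|_\phi^2=\int_0^\infty\phi|f|^2,\qquad \hat f(\kappa)=\int_0^\infty e^{-\kappa\alpha}f(\alpha)\,d\alpha .
\]
Let $\cA$ be the space of functions on $\Omega$ of the form
\begin{equation}\label{dec}
u=u(\infty)+\hat f+S_1+S_k,\qquad S_K=P_Ku,
\end{equation}
with the norm $|u|_\cA=|u(\infty)|+\|f\|_\phi+\|S_1\|_{D_1}+\|S_k\|_{D_k}$. If $u(\infty)=0$ we also put
\[
\|u\|=|u|_\cA+\|f'\|_\phi .
\]
Since $\kappa\hat f=f(0)+\widehat{f'}$, this norm is equivalent to $|u|_\cA+|\kappa u|_\cA$ up to a factor $\Lambda$.

\begin{lemma}\label{alg}
We have $\sup_\Omega|u|+\|u\|_{D_K}\le\Lambda|u|_\cA$ and $|uv|_\cA\le\Lambda|u|_\cA|v|_\cA$.
\end{lemma}

\begin{proof}
By Cauchy--Schwarz, $\|e^{a\alpha}f\|_{L^1}\le a^{-1/2}\|f\|_\phi$. Together with Cauchy's estimates this gives the first claim. Together with Young's inequality it gives $\|f*g\|_\phi\le\Lambda\|f\|_\phi\|g\|_\phi$. Products of two singular parts are bounded by the first claim, since they are sums of their own singular parts. For $\hat fS_K$, write $S_K$ as a Cauchy integral over $\lambda\in\partial D_K$ and use
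\begin{equation}\label{div}
\frac{\hat f(\kappa)}{\kappa-\lambda}=\frac{\hat f(\lambda)}{\kappa-\lambda}-\hat u_\lambda(\kappa),\qquad
u_\lambda(\alpha)=\int_\alpha^\infty e^{\lambda(\alpha-\alpha')}f(\alpha')\,d\alpha'.
\end{equation}
The first term gives $P_K(\hat fS_K)$. For the second, $\|u_\lambda\|_\phi\le\|f\|_\phi/\operatorname{Re}\lambda$ because $\phi$ increases.
\end{proof}

\section{The Weyl function and trace formulas}\label{weyl}

Let $h$ be smooth and vanish near $t=0$. Then \eqref{KdV} has a unique global solution which is continuous in $t$ with values in every $H^j(\mathbb R_+)$. On finite time intervals it depends continuously on $h$ (see \cite{Fam}, and \cite{BWin} for $c=1$). Kato's weighted $L^2$ estimate \cite{Kato} and interpolation give the same for $e^{rx}q$, for every $r>0$.

Hence the Jost solution $\psi\sim e^{-\kappa x+\omega t}$ of $\psi_{xx}=(q+\kappa^2)\psi$ is entire in $\kappa$. The Weyl function $m(\kappa,t)=\psi_x/\psi|_{x=0}$ is meromorphic, and $m+\kappa$ has an asymptotic expansion in negative powers of $\kappa$ in every right half-plane. The Lax equation $\psi_t=(2q-4\kappa^2-c)\psi_x-q_x\psi$ gives
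\begin{equation}\label{ric}
m_t=(2h-4\kappa^2-c)(h+\kappa^2-m^2)+2q_x(0,t)m-q_{xx}(0,t).
\end{equation}

We build $h$ from truncated traces of solitons. Let $0\le\chi\le1$ be an even cutoff with $|\dot\chi|\le C$, equal to $1$ for $|t|\le L-2$ and to $0$ for $|t|\ge L-1$. Put
\[
\bar s=\operatorname{sgn}t,\qquad d=\chi(t)\big(\tanh(\omega(1)t)-\bar s\big),\qquad s=\bar s+d,\qquad H=-2(1-s^2).
\]
We call $H$, on $[-L,L]$, a \emph{pulse}. The defect $\nu=\dot s-\omega(1)(1-s^2)$ is supported in $L-2\le|t|\le L-1$. For $t>0$ it equals $-2\dot\chi e^{-2\omega(1)t}+O(e^{-4\omega(1)L})$ there. Therefore
\begin{equation}\label{nu}
|\nu|\le Ce^{-2\omega(1)L},\qquad
\int_0^Le^{2\omega(1)t}\nu\,dt=2+O(e^{-2\omega(1)L}).
\end{equation}
A \emph{fast pulse} has $L=T/8$, so that $|\nu|\le e^{-T/2}$. A \emph{slow pulse} is a pulse in the variables rescaled by \eqref{scaling} with $\lambda=k$, with $L$ chosen so that $2ke^{-2\omega(1)L}=\zeta$ in those variables. Its true duration is $O(T^{7/4})$. During a slow pulse the formulas of this section are read in the rescaled variables, where $\kappa,a,c$ become $\kappa/k,a/k,c/k^2$. Rescaling changes our norms by factors $\Lambda$ at most.

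To remove the soliton that is being emitted, we apply two Darboux transformations. Define $\tilde m,\hat m,N,R$ by
\begin{equation}\label{darboux}
\begin{gathered}
(m-s)(\tilde m+s)=\kappa^2-1=(\hat m-\bar s)(\tilde m+\bar s),\\
N=\hat m+\kappa,\qquad
R=\frac{N}{2\kappa-N}=-\frac{\kappa+\bar s}{\kappa-\bar s}\cdot\frac{\kappa+\tilde m}{\kappa-\tilde m}.
\end{gathered}
\end{equation}
Between pulses we take $d=0$. Then $N=m+\kappa$, and $R$ is a reflection coefficient of $q(\cdot,t)$ extended by zero. At the center of a pulse $\tilde m$ is continuous, so $R$ and $N$ jump:
\begin{equation}\label{jump}
R^+=B^2R^-,\qquad N^+=\frac{B^2N^-}{1+2N^-/(\kappa-1)^2},\qquad B=\frac{\kappa+1}{\kappa-1}.
\end{equation}
This is the classical phase shift caused by a soliton.

The exact soliton has boundary values $H$, $2sH$, $H^2+4s^2H$. We measure the deviation from them by $g=(g_0,g_1,g_2)$, where
\begin{gather*}
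g_0=h-H,\qquad g_1=q_x(0,t)-2sH,\\
g_2=q_{xx}(0,t)-H^2-4s^2H-g_0(2h+2H-c).
\end{gather*}
The right side of \eqref{ric} differs from that for the soliton by $-2g_0(\kappa^2+m^2)+2g_1m-g_2$. If $g=0$ and $\nu=0$, substitution shows that $\tilde m$ and $\hat m$ solve \eqref{ric} with $q=0$. Put
\[
U_1=1+\frac{d(\hat m-\bar s)}{\kappa^2-1},\qquad U_2=mU_1=\hat m-\bar s+sU_1 .
\]
Since $\partial\hat m/\partial m=U_1^2$, the chain rule gives
\begin{equation}\label{N}
\begin{split}
N_t={}&-2\omega N+(4\kappa^2+c)N^2-2g_0(\kappa^2U_1^2+U_2^2)+2g_1U_1U_2-g_2U_1^2\\
&+\nu\Big(\frac{(\hat m-\bar s)^2}{\kappa^2-1}-U_1^2\Big).
\end{split}
\end{equation}

We call $N$ \emph{admissible} if it has no poles in $\Omega$. By the Paley--Wiener theorem it then has the form \eqref{dec}, with $N(\infty)=0$ and with real $f$ whose derivatives all have finite norm $\|\cdot\|_\phi$. Admissibility is an open condition in $t$. By Lemma \ref{alg} it persists as long as $\|N\|$ stays small, also across the jump \eqref{jump}.

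At $N=0$ we have $U_1=1-d/(\kappa-\bar s)$. Hence, when $\|N\|\le1$ and $|g_0|\le1$, equation \eqref{N} has the form
\begin{equation}\label{Nsplit}
N_t=-2\omega N-\Pi+\Gamma+\cQ .
\end{equation}
Here $\Pi$ is a polynomial,
\[
\Pi=4g_0\kappa^2+(2g_1+O(g_0))\kappa+g_2+O(|g_0|+|g_1|),
\]
in which the $O$-terms vanish if $d=0$. Next, $\Gamma$ is a combination of $(\kappa-\bar s)^{-1}$ and $(\kappa-\bar s)^{-2}$ with coefficients $O(|d||g|)$. Finally, by Lemma \ref{alg},
\begin{equation}\label{Q}
|\cQ|_\cA\le\Lambda\big(\|N\|^2+|g|\,\|N\|+|\nu|\big).
\end{equation}

Let $N\sim\sum_{j\ge1}N_j\kappa^{-j}$ at infinity. The polynomial part of the right side of \eqref{Nsplit} must vanish, and $\cQ(\infty)=4N_1^2+4g_0N_1$. This gives the trace formulas that we need:
\begin{equation}\label{trace}
\begin{gathered}
N_{j+1}=f^{(j)}(0)+\sum_{D_1\cup D_k}\operatorname{Res}\,\kappa^jN,\\
g_0=-2N_1,\qquad |g|\le C(|N_1|+|N_2|+|N_3|).
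\end{gathered}
\end{equation}

\section{Stability of the soliton train}\label{stab}

A \emph{beat} is a time interval of length between $T/2$ and $T^2$ that carries one fast pulse, centered $T/4$ after its start. For a beat or a slow pulse put
\[
X^2=\sup\|N\|^2+\int|g|^2dt .
\]
The next proposition says that everything is controlled by the poles near $k$. As in \cite{Kato,PW}, an exponential weight turns drift to the left into decay.

\begin{proposition}\label{prop}
Suppose that $N$ is admissible with $\|N\|\le\delta\le\eps^{1/4}$ at some moment.

{\rm(i)} Let a sequence of beats follow, during which
\begin{equation}\label{input}
|g_0|+|\dot g_0|+\|P_kR\|_{D_k}\le\iota,\qquad e^{-T/2}\le\iota\le\eps^{1/4}.
\end{equation}
Then $N$ stays admissible on the first beat and $X\le\Lambda(\delta+\iota)$ there. If all the beats have length at most $T$, then $N$ stays admissible and $X\le\Lambda(e^{-an/4}\delta+\iota)$ on the $n$th beat. If \eqref{input} holds only up to some time, so do the conclusions.

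{\rm(ii)} If a slow pulse follows instead, with $|g_0|+|\dot g_0|\le\zeta$, then $N$ stays admissible and $X\le\Lambda(\delta+\zeta)$.
\end{proposition}

\begin{proof}
Consider a beat $[t_-,t_+]$ with the pulse centered at $0$, and assume provisionally that $X\le\eps^{1/5}$. Write $f_j=f^{(j)}(0)$, $S=\|S_1\|_{D_1}$, $\rho=(1+t^2)^{-1}$, and
\[
E_j=\|f^{(j)}\|_\phi^2,\qquad E_*=\int_0^\infty e^{-\alpha}f^2\le C(E_1+f_0^2).
\]
Let $I$ stand for $\Lambda(|g_0|+|\dot g_0|+\|S_k\|_{D_k}+|\cQ|_\cA)$, and $\cE$ for $\Lambda(\iota^2+X^4)$. Since $N=2\kappa R/(1+R)$, we have $\|S_k\|_{D_k}\le\Lambda(\iota+X^2)$. So \eqref{Q} gives $\int I^2dt\le\cE$.

\emph{Step 1: the equations.} Note that $|d|\le C\rho^2$ and $\|2\omega-8\|_{D_1}\le3$. We project \eqref{Nsplit} onto the three parts in \eqref{dec} and use \eqref{trace}. This gives
\begin{equation}\label{facts}
\begin{gathered}
\dot S\le-5S+C\rho^2|g|+I,\qquad |f_0|\le S+I,\\
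|\dot f_0|\le CS+C\rho^2|g|+I,\qquad |g|\le C(|f_1|+|f_2|+S)+I,
\end{gathered}
\end{equation}
and $f_t+8f'''+2cf'=r_1+r_2$ for $\alpha>0$. Here $r_1$ comes from $\Gamma$ and $r_2$ from $\cQ$, so
\[
|r_1|+|r_1'|\le C\rho^2|g|(1+\alpha)e^{-\alpha},\qquad\|r_2\|_\phi\le I .
\]

\emph{Step 2: energy estimates.} If $u_t+8u'''+2cu'=r$ and $\varphi(0)=1$, then
\begin{align*}
\frac d{dt}\int\varphi u^2={}&\int\big[-24\varphi'u'^2+(8\varphi'''+2c\varphi')u^2+2\varphi ur\big]\\
&+\big[16uu''-8u'^2-16\varphi'uu'+(8\varphi''+2c)u^2\big]_{\alpha=0}.
\end{align*}
Take $u=f$, first with $\varphi=\phi$ and then with $\varphi=e^{-\alpha}$:
\begin{align*}
\dot E_0&\le-48aE_1+Ca^3E_0+C(f_0^2+|f_0f_2|)+C\rho^2|g|E_*^{1/2}+I^2,\\
\dot E_*&\le-7f_1^2+CE_1+C(f_0^2+|f_0f_2|)+C\rho^2|g|E_*^{1/2}+I^2 .
\end{align*}
Next take $u=f'$, $\varphi=\phi$, and substitute $8f_3=r_1(0)+r_2(0)-\dot f_0-2cf_1$. The terms with $r_2$ combine to $-2\int(\phi f')'r_2$. We absorb this, and also $Ca^2f_1^2\le Ca^2\sqrt{E_1E_2}$, by means of the term $-48aE_2$. The result is
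\[
\dot E_1\le-7f_2^2+Ca^3E_1+2|f_1\dot f_0|+C\rho^2|g|(|f_1|+E_1^{1/2})+I^2 .
\]
Put
\[
\cF=E_1+C_1\rho E_*+S^2/\rho,\qquad \cD=f_2^2+\rho f_1^2+S^2/\rho .
\]
We use \eqref{facts}, $|\dot\rho|\le\rho$, $1/\rho\le\Lambda$, and Young's inequality. The cross term $C|f_1|S$ in $\dot E_1$ is at most $C\rho f_1^2+S^2/\rho$. Every other cross term contains $I$ or a factor $\rho$. Fix $C_1$ so large that $-7C_1\rho f_1^2$ dominates the multiples of $\rho f_1^2$ coming from $\dot E_1$ and $\dot S$. Then, for $t\ne0$,
\begin{align}
\dot\cF+\cD&\le C(\rho+a^3)\cF+I^2,\label{F}\\
\dot E_0&\le-48aE_1+Ca^3E_0+C\sqrt\rho\,\cD+C\rho\cF+I^2.\label{E}
\end{align}

\emph{Step 3: the jump.} By Lemma \ref{alg}, $\|N^+-B^2N^-\|\le\Lambda X^2$. Let $u=u_1$ be as in \eqref{div}, so that $f=u-u'$ and $\|u'\|_\phi^2\le E_1$. Multiplication by $-B=-1-2/(\kappa-1)$ replaces $f$ by $u+u'$. It also adds the singular term $-2u(0)/(\kappa-1)$, where $u(0)^2\le E_*$. The change in $E_0$ is
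\[
2\int\phi\,(u^2)'\le-4a\|u\|_\phi^2\le-2aE_0+4aE_1 .
\]
By the same computation $E_1$ does not increase. Applying this twice, we obtain
\begin{equation}\label{gain}
E_0^+\le(1-2a)E_0^-+C\cF^-+\cE,\qquad \cF^+\le C\cF^-+\cE .
\end{equation}

\emph{Step 4: one beat.} The integral of $\rho+a^3$ over a beat is bounded. So \eqref{F} and \eqref{gain} give
\begin{equation}\label{mono}
\cF(t')+\int_t^{t'}\cD\le C\cF(t)+\cE\qquad(t<t').
\end{equation}
Let $\cV=E_0+E_1+T^2S^2$. From \eqref{facts} and \eqref{E}--\eqref{mono} we get $X^2\le\Lambda\cV(t_-)+\cE$, and hence
\begin{equation}\label{X}
X^2\le\Lambda(\cV(t_-)+\iota^2).
\end{equation}
This holds on every initial part of the beat and improves the provisional bound. The first claim follows by continuity.

Now let the length be at most $T$, and put $t_1=-T/8$. On $[t_-,t_1]$ we have $\rho\le CT^{-2}$ and $\cF\le C(E_1+\cD)+I^2$. Take $t'=t_1$ in \eqref{mono} and average over $t\in[t_-,t_1]$:
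\[
\cF(t_1)\le\frac CT\int_{t_-}^{t_1}E_1+\frac CT\cF(t_-)+\cE .
\]
Since $a^3T=1/T=o(a)$, integration of \eqref{E} with \eqref{gain} and \eqref{mono} yields
\[
E_0(t_+)\le(1-a)E_0(t_-)-a\int_{t_-}^{t_1}E_1+\frac CT\cF(t_-)+C\cF(t_1)+\cE .
\]
Also $(E_1+T^2S^2)(t_+)\le C\cF(t_1)+\cE$ and $\cF(t_-)\le C(E_1+T^2S^2)(t_-)+\cE$. We add these estimates. Because $aT\to\infty$, the integral of $E_1$ has a negative coefficient, and $\cV(t_+)\le(1-a)\cV(t_-)+\cE$. By \eqref{X},
\[
\cV(t_+)\le(1-a/2)\cV(t_-)+\Lambda\iota^2 .
\]
Iteration proves (i).

For (ii), repeat the proof of \eqref{X} in the rescaled variables. It applies because $a/k\to0$ and $a^3$ times the duration is scale invariant. The two discs exchange roles. The singular part in the fast disc needs no hypothesis. Indeed $\Gamma$ has no pole there, so its norm grows at a rate at most $\Lambda|\cQ|_\cA$. At the jump it is multiplied by a bounded factor, up to an error $\Lambda X^2$. It is therefore at most $\Lambda(\delta+\zeta+X^2)$.
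\end{proof}

\section{Three operations on slow solitons}\label{ops}

In this section $h$ may differ from the prescribed function by at most $e^{-T}$ in the $C^1$ norm. By \eqref{N},
\begin{equation}\label{R}
R_t=-2\omega R+e_0+e_1R+e_2R^2,
\end{equation}
where the $e_j$ are rational in $\kappa$ and linear in $(g,\nu)$. During a beat they are analytic and $O(\Lambda(|g|+|\nu|))$ in $\overline{D_k}$. During a slow pulse they may in addition have a pole of order at most two at $k$. Let $\mu(\kappa;t,t')$ be the product of $e^{-2\omega(\kappa)(t-t')}$ and the jump factors $B^2$ between $t'$ and $t$. Then
\begin{equation}\label{duh}
R(t)=\mu(t,0)R(0)+\int_0^t\mu(t,t')(e_0+e_1R+e_2R^2)\,dt'.
\end{equation}
At a simple pole, $R=\varrho/(\kappa-\kappa_0)+R^\circ$, equation \eqref{R} gives
\begin{equation}\label{pole}
\dot\kappa_0=e_2\varrho,\qquad
\dot\varrho=\varrho\,(-2\omega+e_1+2e_2R^\circ+\varrho\,\partial_\kappa e_2),
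\end{equation}
with all functions evaluated at $\kappa_0$. Where the $e_j$ are analytic, $R$ is a quotient of analytic functions without common zeros. So the number of its poles in such a region is constant as long as $R$ stays finite on the boundary.

Put
\[
\kappa=k+\eps z,\qquad G=\{|z|<1/4\},\qquad F(z)=\frac\eps\zeta\,P_kR .
\]
A \emph{state} is a real rational function
\begin{equation}\label{state}
F=F_G+\frac w{z-p},\qquad w>0,\quad p\le-\tfrac12,
\end{equation}
where $F_G$ vanishes at infinity and has all its poles in $G$. The second term may be absent. A state is \emph{bounded} if $\|F_G\|_G+w+|p|\le C$. We write $F\approx F^0$ if both functions have the same number of poles outside $G$ and their components $F_G,w,p$ differ by $o(1)$. The solution is \emph{calm} at a given moment if $N$ is admissible and $\|N\|\le\Lambda\zeta$. Finally, let
\[
\theta=\zeta^2/\eps^2=\eps^{18},\qquad\tau_*=\log(1/\theta).
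\]

A \emph{flight of length $\tau$} consists of $\lfloor\tau/(\eps\Theta'(k))\rfloor$ beats of length $T$. It acts on residues as the Toda flow does in Moser's variables \cite{Moser}.

\begin{lemma}[Flight]\label{flight}
Let the solution be calm with state $F$, and let $0<\tau\le\tau_*$. Suppose that the states
\[
F^{\tau'}=P_G(e^{-\tau'z}F_G)+\frac{we^{-\tau'p}}{z-p},\qquad0\le\tau'\le\tau,
\]
are bounded. Then after a flight of length $\tau$ the solution is calm and its state is $\approx F^\tau$.
\end{lemma}

\begin{proof}
Assume provisionally that the components of the actual function stay within $1/10$ of those of $F^{\tau'}$. Proposition \ref{prop} gives $X\le\Lambda\zeta$ on each beat. The flight lasts at most $\Lambda/\eps$, so
\[
\int\sup_{D_k}|e_j|\,dt\le\Lambda\zeta/\eps,\qquad \|R\|_G\le\Lambda\zeta/\eps .
\]
Over $n$ whole beats $\mu=e^{-n\Theta}$. For bounded $z$, a part of a beat contributes a factor $1+o(1)$. Since $\Theta(k)=0$, it follows that $\mu=e^{-\tau'z}(1+o(1))$ for bounded $z$, where $\tau'$ is the length flown.

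Apply $P_G$ to \eqref{duh}. The term with $e_0$ is analytic and drops out. The first term contributes $P_G[(1+o(1))F_G^{\tau'}]$ to $F_G$. The other terms contribute at most $\Lambda e^{\tau/4}\zeta/\eps\le\Lambda\eps^{9/2}$. By \eqref{pole}, the outer pole $\kappa_0$ moves by $O(\Lambda\zeta^2/\eps)$, and its residue is multiplied by $e^{-\tau'p}(1+o(1))$. No pole crosses $\partial G$ or $\partial D_k$. This improves the provisional assumption and proves the lemma.
\end{proof}

\begin{lemma}[Birth]\label{birth}
Let the solution be calm with a bounded state \eqref{state}. After a slow pulse it is calm, and the new components are
\[
F_G'=\frac1z+O(\Lambda\eps^5),\qquad p'=p+o(1),\qquad w'=\theta wp^{-2}(1+o(1)).
\]
If there was no pole outside $G$, there is none afterwards.
\end{lemma}

\begin{proof}
By Proposition \ref{prop}(ii), $X\le\Lambda\zeta$. On the part of $\overline{D_k}$ with $|z|\ge1/8$ we then have $|\mu|\le\Lambda\eps^{-2}$ and $\int|e_j|\,dt\le\Lambda\zeta\eps^{-2}$. So \eqref{duh} and a continuity argument give $|R|\le\Lambda\zeta\eps^{-4}$ on $\overline{D_k}$ outside $G$ and outside $|z-p|<1/10$. The same bound holds for $\|R\|_G$.

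By \eqref{pole}, the outer pole moves by $o(\eps/\Lambda)$. Up to a factor $1+o(1)$, its residue is multiplied by $\zeta/2k$ on each half of the pulse and by $(2k/\eps p)^2$ at the center. This gives $p'$ and $w'$.

For $F_G'$, use \eqref{duh} in the rescaled variables, starting just after the center of the pulse. There $\|\mu(L,t)\|_G\le Ce^{-2\omega(1)(L-t)}$. The initial term and the terms with $e_1,e_2$ are $O(\Lambda\zeta^2\eps^{-6})$. The function $2\kappa e_0$ is the right side of \eqref{N} at $N=0$, so
\[
P_Ge_0=\frac\nu{\kappa-1}+O\big(\Lambda\eps^{-2}|d|(|g|+|\nu|)\big).
\]
Since $|d|e^{-2\omega(1)(L-t)}\le\Lambda\zeta$, the error here contributes $O(\Lambda\zeta^2\eps^{-2})$. By \eqref{nu}, in the original variables,
\[
P_GR=\frac\zeta{\kappa-k}+O(\Lambda\zeta^2\eps^{-6}).
\]
Multiplying by $\eps/\zeta$ gives the claim.
\end{proof}

In the third operation we pull the slow solitons toward the boundary, apply a weak bump, and let them return. Let $n$ be the least integer with
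\[
\mu_0:=e^{n\omega(k)T}\ge\eps^{2/3}/\zeta,
\]
and put $\ell=nT/2=O(T^{7/4})$. A \emph{kick of strength $\beta$} consists of $n$ beats of length $T/2$, one beat of length $T+\ell$, and $T$ beats of length $T$. Let $[t_*,t_*+\ell]$ be the last part of the long beat. On it we set
\begin{equation}\label{bump}
h(t)=\beta\eta\,\chi_1(t-t_*),\qquad \eta=-\frac{2k\eps}{\zeta\mu_0\,\omega'(k)}=O(\Lambda\eps^{1/3}).
\end{equation}
Here $\chi_1$ is a fixed nonnegative bump in $C_c^\infty(0,1)$, normalized by $\int e^{-2\omega(k)t}\chi_1\,dt=1$. Note that $h$ is affine in $\beta$ and the duration does not depend on $\beta$.

\begin{lemma}[Kick]\label{kick}
Let $\beta$ be bounded, and let $F^0$ and $F^1=F^0/(1-\beta F^0)$ belong to a fixed compact family of states. If the solution is calm with state $F\approx F^0$, then after a kick of strength $\beta$ it is calm and its state is $\approx F^1$. The constant $\Lambda$ in the final calmness bound does not depend on that in the initial one.
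\end{lemma}

\begin{proof}
Start the clock at the beginning of the kick and let $\mu(t)=\mu(k;t,0)$. Then $\mu(t_*)=\mu_0$ and $\mu\le C\mu_0$. On the last $T$ beats $\mu\le C$, and $\mu=1$ at the end. Define $\Phi$ by $P_kR=\mu(t)\zeta\Phi/\eps$, and let $Z=\eps^{-1/6}$.

Assume provisionally that $\Phi$ has no poles in $|z|\ge Z$, and that $\sup|z\Phi|$ over that region exceeds its initial value by at most $1$. Then $\|P_kR\|_{D_k}\le\Lambda\zeta\mu$. Proposition \ref{prop} gives $X\le\Lambda\eps^{2/3}$ before $t_*$ and $X\le\Lambda\eps^{1/3}$ afterwards. On the last beat it gives $X\le\Lambda(e^{-aT/4}+\zeta)$. Since $e^{-aT/4}\le\zeta$, this is the asserted calmness.

\emph{Step 1: reduction to one coefficient.} Apply $P_k$ to \eqref{R}:
\[
\Phi_t=P_k[v\Phi+b\Phi^2],\qquad b=\frac{\mu\zeta e_2}\eps,\quad
v=2\omega(k)-2\omega+e_1+2e_2(R-P_kR).
\]
Let $b_0(t)$ be the value of $b$ at $\kappa=k$. With suprema over $|z|\le2Z$, we have
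\[
\int|b_0|\,dt\le\Lambda,\qquad \int\sup(|v|+|b-b_0|)\,dt\le\Lambda\eps^{1/3}.
\]
Clearly $P_k(b_0\Phi^2)=b_0\Phi^2$. On the other terms $P_k$ acts by subtracting a Cauchy integral over $|z|=2Z$. Hence
\[
\Phi_t=b_0\Phi^2+v_0+v_1\Phi+v_2\Phi^2,
\]
where the $v_j$ are analytic in $|z|\le Z$ and $\int\sup|v_j|\,dt\le\Lambda\eps^{1/3}$ there. In the same way, each of the $O(T)$ jumps is an affine map with analytic coefficients within $\Lambda\eps Z$ of the identity.

Consider the linear $2\times2$ system behind this Riccati equation. For $v_j=0$ its propagator is unipotent and bounded by $\Lambda$. Treating the $v_j$ and the jumps as a perturbation, we find
\begin{equation}\label{mob}
\Phi(t)=\frac{(1+u_1)F+u_2}{1+u_3-\big(\int_0^tb_0+u_4\big)F},
\end{equation}
with $u_j$ analytic and $O(\Lambda\eps^{1/3})$ in $|z|\le Z$. On $|z|=Z$ this gives $z\Phi=zF+o(1)$, which improves the provisional assumption.

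\emph{Step 2: the integral of $b_0$.} Times outside $[t_*,t_*+\ell]$ contribute $O(\Lambda\eps^{1/3})$ to $\int b_0$. Inside this interval $d=\nu=0$, so $\Gamma=0$ and $e_2=-\Pi(-\kappa)/2\kappa$. Put
\[
\tilde\Pi(\kappa)=\int_0^\ell e^{-2\omega(k)t}\,\Pi(\kappa,t_*+t)\,dt .
\]
This is a quadratic polynomial with leading coefficient $4\beta\eta+O(\Lambda e^{-T})$. We eliminate the unknown boundary values as one does with the global relation \cite{Fokas}. We have
\[
\omega(\kappa)+\omega(k)=(\kappa+k)(4\kappa^2-4k\kappa+4k^2+c).
\]
The roots $\kappa_\pm\sim ke^{\pm i\pi/3}$ of the second factor lie in $\Omega$. At these points $e^{-2\omega(k)t}$ is an integrating factor for \eqref{Nsplit}, so
\[
\tilde\Pi(\kappa_\pm)=N(\kappa_\pm,t_*)-\mu_0^{-1}N(\kappa_\pm,t_*+\ell)+O\Big(\Lambda\int|\cQ|_\cA\Big)=O(\Lambda\eps^{2/3}).
\]
Thus $\tilde\Pi$ is $\beta\eta$ times the second factor, up to $O(\Lambda\eps^{2/3})$ in the coefficients. That factor equals $\omega'(k)$ at $-k$. By \eqref{bump},
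\[
\int b_0\,dt=-\frac{\zeta\mu_0}{2k\eps}\tilde\Pi(-k)+o(1)=\beta+o(1).
\]
At the end of the kick $\Phi$ is the new function $F$. Formula \eqref{mob} shows that it is within $o(1)$ of $F^1$ in $\|\cdot\|_G$ and has no poles for $|z|\ge C$. Rouch\'e's theorem locates its poles in $1/4\le|z|\le C$, and contour integration gives the residue.
\end{proof}

\section{How periodic forcing produces chaos}\label{chaos}

Let $M$ be a large constant and $\sigma\in[0.9,1.1]$. One period of our boundary data consists of a slow pulse, a flight of length $\tau_*$, and then the five operations
\begin{equation}\label{five}
\text{kick }{-\sigma M},\quad\text{flight }\tfrac1M,\quad\text{kick }\sigma Me^{-8},\quad\text{flight }\tfrac{19}M,\quad\text{kick }\sigma Me^{-20}.
\end{equation}
The resulting function has the form $h_0+\sigma h_1$. Both $h_0$ and $h_1$ are smooth, vanish near $t=0$, and have a period $P$ that does not depend on $\sigma$. Let $t_0$ be the time at which the first flight of length $\tau_*$ ends.

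In the limit $T\to\infty$, a kick is the map $F\mapsto F/(1-\beta F)$, and a flight multiplies the residue at each pole $p$ by $e^{-\tau p}$. Apply these limiting operations, in the order \eqref{five}, to
\[
F_y=\frac1z+\frac y{z+1},\qquad y\in\{0\}\cup[5,8].
\]
Let $\pi(\sigma,y)$ be the leftmost pole of the result. It is a continuous function. The next lemma, which supplies the folding, is proved in the Appendix.

\begin{lemma}\label{model}
Let $M$ be large, and let $V=\sigma(1+y)\le8-e^{-14}$.

{\rm(i)} The result of each of the first four operations is a state with $p\le-1$. If $\pi\le-0.9$, the final result is a state as well.

{\rm(ii)} We have $\pi<-1.1$ if $V\in\{0.9,\ 7.98,\ 7.99\}$, and $\pi>-0.9$ if $V\in\{1.1,\ 7,\ 8-e^{-14}\}$.

{\rm(iii)} The function $\pi(\sigma,0)/M$ is analytic, not identically zero, and independent of $M$.
\end{lemma}

The number $y$ can be read off from the solution at one point.

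\begin{lemma}\label{gauge}
Let $x_0=(2k)^{-1}\log(1/\eps)$. If a flight as in Lemma \ref{flight} ends at time $t$ with $F\approx F_y$, then
\[
q(x_0,t)=-\frac{4k\zeta}\eps\,(1+y+o(1)).
\]
\end{lemma}

\begin{proof}
We use a theorem of Simon \cite[Theorem 2.1]{Simon}. For $q\in L^1(\mathbb R_+)$ and large $\kappa$, it states that $m+\kappa=-\int_0^\infty A(x)e^{-2\kappa x}dx$, where $A-q$ is continuous and
\begin{equation}\label{simon}
|A(x)-q(x)|\le Q(x)^2e^{xQ(x)},\qquad Q(x)=\int_0^x|q| .
\end{equation}
At time $t$ we have $N=m+\kappa$, so
\[
A(x)=-2f(2x)-2\sum_{D_1\cup D_k}\operatorname{Res}\,Ne^{2\kappa x}.
\]
Let $x\le x_0=O(T^{3/4})$. The first term is $O(\Lambda\zeta)$. During the last $T/2$ units of time $d=\nu=0$, and so $\|P_1\cQ\|_{D_1}\le\Lambda(\|N\|+|g|)\|S_1\|_{D_1}$. Hence $\|S_1\|_{D_1}\le e^{-2T}$, and the poles in $D_1$ contribute $O(e^{-T})$.

In $D_k$ the poles of $N=2\kappa R/(1+R)$ lie inside $|z|=2$, because $R$ is small outside. Integrating over that circle gives
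\[
A(x)=-4k\zeta e^{2kx}(1+y+o(1))+O(\Lambda\zeta).
\]
In particular $|A|\le\Lambda\zeta/\eps$ on $[0,x_0]$. By \eqref{simon} and continuity in $x$, also $Q(x_0)\le\Lambda\zeta/\eps$. Thus $q(x_0,t)=A(x_0)+O(\Lambda\zeta^2/\eps^2)$.
\end{proof}

\begin{theorem}\label{thm}
For every real $c$ there exist positive numbers $P,x_0,t_0,\delta$, a compact interval $\Sigma$, disjoint compact intervals $I_0,I_1$, and smooth real $P$-periodic functions $h_0,h_1$ vanishing near $t=0$, with the following property.

Let $(\xi_n)_{n\ge1}$ be any sequence of zeros and ones. Let $\tilde h$ be any smooth real function vanishing near $t=0$ with $\|\tilde h\|_{C^1(\mathbb R_+)}\le\delta$, for example $\tilde h=0$. Then there is $\sigma\in\Sigma$ such that the solution of \eqref{KdV} with $h=h_0+\sigma h_1+\tilde h$ satisfies
\[
q(x_0,t_0+nP)\in I_{\xi_n}\qquad\text{for all }n\ge1 .
\]
\end{theorem}

\begin{proof}
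Put $J_0=[7,7.98]$ and $J_1=[7.99,8-e^{-14}]$. By Lemma \ref{model}(ii), some closed interval $\Sigma\subset[0.9,1.1]$ is mapped onto $[-1.1,-0.9]$ by $\pi(\cdot,0)$. By (iii), its length tends to zero as $M\to\infty$. Fix $M$ so large that $\max\Sigma/\min\Sigma<7.99/7.98$. Then the two intervals
\[
\{V/\sigma:\ V\in J_i,\ \sigma\in\Sigma\},\qquad i=0,1,
\]
are disjoint. Enlarge them slightly, keeping them disjoint, and multiply them by $-4k\zeta/\eps$. This defines $I_0$ and $I_1$. Let $\delta=e^{-T}$.

Let $\mathcal K$ be the family of final results in Lemma \ref{model} for which $\pi\in[-1.1,-0.9]$. It is a compact family of states, independent of $T$. We construct closed intervals $\Sigma=\Sigma_0\supset\Sigma_1\supset\cdots$ such that:
\begin{enumerate}
\item[(a)] for $\sigma\in\Sigma_n$, the first $n$ conditions \eqref{main} hold;
\item[(b)] for $\sigma\in\Sigma_n$, at time $(n+1)P$ the solution is calm and its state is $\approx$ an element of $\mathcal K$;
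\item[(c)] the outer pole of that state takes a value below $-1.05$ and a value above $-0.95$ on $\Sigma_n$.
\end{enumerate}

At $t=0$ we have $N=0$. By Lemma \ref{birth}, after any of the slow pulses
\begin{equation}\label{reset}
P_G(e^{-\tau z}F_G')=\frac1z+O(\Lambda\eps^5e^{\tau/4})=\frac1z+o(1),\qquad0\le\tau\le\tau_* ,
\end{equation}
because $e^{\tau_*/4}=\eps^{-9/2}$. So by Lemma \ref{flight} the state at time $t_0$ is $\approx F_0$. Lemmas \ref{flight}, \ref{kick} and \ref{model} now give (b) and (c) for $n=0$.

Suppose that $\Sigma_{n-1}$ has been constructed. Let $w',p'$ be the outer components after the next slow pulse. They describe a simple pole of $R$, so they are continuous in $\sigma$. By Lemma \ref{birth},
\[
y(\sigma):=w'e^{-\tau_*p'}=\theta^{\,1+p'}e^{O(1)} .
\]
By (c), $y$ takes both very small and very large values on $\Sigma_{n-1}$. Hence some closed subinterval $\Sigma'$ is mapped onto $J_{\xi_n}$ by $\sigma(1+y(\sigma))$. On $\Sigma'$ we have $y\in[5,8]$, and therefore $p'=-1+o(1)$. By \eqref{reset}, Lemma \ref{flight} applies, and the state at time $t_0+nP$ is $\approx F_{y(\sigma)}$. Lemma \ref{gauge} gives $q(x_0,t_0+nP)\in I_{\xi_n}$.

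By Lemma \ref{model}(ii), the continuous function $\pi(\sigma,y(\sigma))$ takes values below $-1.1$ and above $-0.9$ on $\Sigma'$. Choose a closed interval $\Sigma_n\subset\Sigma'$ that it maps onto $[-1.1,-0.9]$. Applying Lemmas \ref{flight} and \ref{kick} to the operations \eqref{five}, we obtain (b) and (c).

Errors do not accumulate from one period to the next. The step above uses only the calmness bound at time $nP$, property (c), and the fact that the state lies in a fixed small neighborhood of $\mathcal K$. The last kick restores the calmness bound with a fixed constant. So one large $T$ serves for all $n$. Any $\sigma\in\bigcap_n\Sigma_n$ has the required property. The scaling \eqref{scaling} removes the restriction $|c|\le a^2$.
\end{proof}

\begin{corollary}
Let $q_\sigma$ be the solution of \eqref{KdV} with the periodic data $h_0+\sigma h_1$, and let $\Delta=\operatorname{dist}(I_0,I_1)$.

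{\rm(i)} For uncountably many $\sigma\in\Sigma$, the function $q_\sigma(x_0,\cdot)$ is not the sum of an almost periodic function and a function tending to zero.

{\rm(ii)} For every $n\ge1$ there are $\sigma,\sigma'\in\Sigma$ with $|\sigma-\sigma'|\le2^{-n}$ and
\[
\max_{t\le t_0+nP}|q_\sigma(x_0,t)-q_{\sigma'}(x_0,t)|\ge\Delta .
\]
\end{corollary}

\begin{proof}
Suppose that $q_\sigma(x_0,\cdot)$ is such a sum. Then there is $j\ge1$ such that its values at $t_0+nP$ and $t_0+(n+j)P$ differ by less than $\Delta$ for all large $n$. So $(\xi_n)$ is eventually periodic, and this holds for only countably many sequences. For (ii), the $2^n$ words of length $n$ are realized by $2^n$ parameters in an interval of length at most $0.2$. Take the two closest ones.
\end{proof}

\begin{remark}
Our boundary data are specially designed. Their period is very long, and their amplitude is large compared with $|c|$. The theorem says nothing about sinusoidal data, or about small data when $c=1$. We also do not prove that the chaotic parameters form a set of positive measure.
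\end{remark}

\section{Appendix}

We prove Lemma \ref{model}. Put
\[
\gamma(V)=-1+e^{V-8}+\exp\big(V-20+19V(1-e^{V-8})\big).
\]
First consider a function $W/(z-u)$ with one pole. A kick adds $\beta W$ to $u$, and a flight multiplies $W$ by $e^{-\tau u}$. Start from $u=0$ and $\sigma W=V$. After the three kicks in \eqref{five}, $u$ takes the successive values
\begin{equation}\label{us}
-MV,\qquad-MV(1-e^{V-8}),\qquad MV\gamma(V).
\end{equation}
This proves (iii), and also (i) for $y=0$.

Now let $y\in[5,8]$. Both operations preserve the class of Cauchy transforms of positive measures with two atoms. Such a function can be written as
\[
F=\frac W{z-u-\varsigma/(z-v)},
\]
where $W,u,\varsigma$ are the mass, mean and variance of the measure. Its poles $z_-<z_+$ solve $(z-u)(z-v)=\varsigma$. For $F_y$ we have
\[
W=1+y,\qquad |u|\le1,\qquad v=-1/W\in[-\tfrac16,-\tfrac19],\qquad\varsigma=y/W^2\le\tfrac16 .
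\]
A kick adds $\beta W$ to $u$ and leaves $W,v,\varsigma$ unchanged.

Suppose that $u\le-M/C$. Then $z_-=u+O(1/M)$ and $z_+=v+O(1/M)$, and $z_+$ carries a fraction $O(M^{-2})$ of the mass. A flight of length $\tau=O(1/M)$ keeps the poles and reduces this fraction. So it does not increase $\varsigma$, it changes $u$ and $v$ by $O(1/M)$, and it multiplies $W$ by $e^{-\tau u}(1+O(M^{-2}))$.

Since $V\le8-e^{-14}$, this applies to both flights. Therefore $u$ takes the values \eqref{us} up to $O(1)$. Throughout, $\varsigma\le1/6$ and $v$ stays within $O(1/M)$ of its initial value. This proves the first part of (i). If at the end $z_-\le-0.9$, then
\[
-\tfrac14<v<z_+=v+\frac\varsigma{v-z_-}<\frac{1/6}{0.7}<\tfrac14 ,
\]
which proves the second part.

For (ii), note that $z_-\le u$, and that $z_-=v+O(1/M)$ if $u\ge M/C$. So for large $M$ it suffices to check the sign of $\gamma$ at the six points. The last exponent in $\gamma$ is less than $-2$ at $V=0.9$, so $\gamma(0.9)<0$. It is positive at $V=1.1$ and at $V=7$, so $\gamma>0$ there. For $V=8-r$ with $0<r<1$ it lies between $-13$ and $-12+152r$. Hence
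\[
\gamma(8-e^{-14})>-e^{-14}+e^{-13}>0,
\]
while for $r=0.01$ and $r=0.02$ we have $\gamma(8-r)<-0.009+e^{-8}<0$. The lemma is proved.

\end{document}
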